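\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Stokes Matrices and the Deligne--Simpson Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines when there is an irreducible meromorphic connection on the Riemann sphere with prescribed formal behaviour at its poles. The number of poles, their orders and the formal monodromies are arbitrary. The one restriction is that the irregular types are unramified.

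Fix a rank $n$ and points $a_1,\dots,a_m\in\IP^1$, each with a local coordinate $z$. At $a_i$ choose a finite set $I_i\subset z^{-1}\IC[z^{-1}]$, and for each $q\in I_i$ a conjugacy class $C_q\subset GL_{n_q}(\IC)$, where $n_q\ge1$ and $\sum_{q\in I_i}n_q=n$. (The sets $I_i$ are regarded as disjoint.) A \emph{solution} is an algebraic connection on a rank $n$ bundle over $\IP^1\setminus\{a_1,\dots,a_m\}$ which at each $a_i$ is formally isomorphic to
$$\bigoplus_{q\in I_i}e^q\otimes R_q,$$
with $R_q$ regular singular and having monodromy in $C_q$. The \emph{irregular Deligne--Simpson problem} asks when there is an irreducible solution. If every $I_i$ is $\{0\}$ this is the classical, or tame, problem of finding an irreducible tuple of matrices in given classes with product $1$.

List the roots $\xi_{q,1},\dots,\xi_{q,w_q}$ of the minimal polynomial of $h\in C_q$, with multiplicity. Let $d_{q,l}>0$ be the amount by which the rank drops when $(h-\xi_{q,1})\cdots(h-\xi_{q,l-1})$ is multiplied by $h-\xi_{q,l}$. For an integer vector $\beta=(\beta_{q,l})$ put $\beta_q=\sum_l\beta_{q,l}$. Let $\cL$ be the lattice of those $\beta$ for which $r=\sum_{q\in I_i}\beta_q$ is independent of $i$, so that $d\in\cL$. Define $\xi^\beta=\prod\xi_{q,l}^{\beta_{q,l}}$ and
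\begin{equation}\label{eq:p}
2p(\beta)=2-2r^2+\sum_{i=1}^m\Bigl(r^2-\sum_{q\in I_i,\,l}\beta_{q,l}^2+\sum_{q,q'\in I_i}\deg(q-q')\,\beta_q\beta_{q'}\Bigr),
\end{equation}
where $\deg$ is the order of the pole and $\deg0=0$. Section \ref{sn:roots} embeds $\cL$ in the root lattice of an explicit star-shaped graph. We call $\beta\in\cL$ a \emph{positive root} if its image is one. Our main theorem is the following.

\begin{thm}\label{thm:main}
There is an irreducible solution if and only if

1) $d$ is a positive root and $\xi^d=1$, and

2) $p(d)>p(\beta^1)+\dots+p(\beta^s)$ whenever $d=\beta^1+\dots+\beta^s$ with $s\ge2$, where the $\beta^j\in\cL$ are positive roots with $\xi^{\beta^j}=1$.
\end{thm}

For example, take $n=2r$ and two poles, each with $I_i=\{\pm1/z\}$, and let the four classes $C_q\subset GL_r(\IC)$ be scalar. Then $d$ is $r$ times the basic imaginary root of $\widetilde D_4$. An irreducible solution exists exactly when the product of the four scalars is a primitive $r$th root of unity.

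A related picture appears in Boalch's paper \cite{Bo01}. It identifies the Stokes data at a double pole with the Poisson Lie group $G^*$ of pairs $(b_-,b_+)$ of opposite triangular matrices, with monodromy $b_-^{-1}b_+$ in the big cell. It then uses the monodromy map $\g^*\to G^*$ to turn additive statements into multiplicative ones. Our big cell resembles the first idea, and we use a version of the second.

If $t$ is a generic diagonal matrix then $b_-^{-1}b_+=(b_-^{-1}t^{-1})(tb_+)$ is a product of two matrices in fixed conjugacy classes, with opposite flags of eigenspaces. So Stokes data form a `big cell' in a space of tame monodromy data, and this persists for poles of any order. The difficulty is that the tame space, which may be a single point, could miss the big cell altogether. For generic eigenvalues we exclude this by a calculation modelled on the Poisson bracket. We then pass to the additive side of the monodromy map, where the integer translates of any exponent are Zariski dense, and thereby reach all eigenvalues. The outcome can also be stated without roots:

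\begin{thm}\label{thm:unfold}
There is an irreducible solution if and only if the unfolded tame problem of Section \ref{sn:roots} has an irreducible solution, for one (equivalently, every) generic choice of the unfolding constants.
\end{thm}

Now suppose that only $a_1$ is irregular, so that $I_i=\{0\}$ for $i\ge2$. Let $\Gamma'$ be the following graph. It has a node for each $q\in I_1$, and distinct nodes $q,q'$ are joined by $\deg(q-q')-1$ edges. For every $q\in\bigsqcup I_i$ it has a chain of nodes $[q,1],\dots,[q,w_q-1]$. The node $[q,1]$ is joined to $q$ if $q\in I_1$, and to all the nodes in $I_1$ otherwise. Identify $\cL$ with the root lattice of $\Gamma'$ by giving $\beta$ the coordinate $\beta_q$ at $q\in I_1$ and $\sum_{l'>l}\beta_{q,l'}$ at $[q,l]$.

\begin{thm}\label{thm:graph}
If only one pole is irregular, the positive roots in $\cL$ are the positive roots of $\Gamma'$, and $1-p$ is the quadratic form of $\Gamma'$. Hence Theorem \ref{thm:main} holds with the Kac--Moody root system of $\Gamma'$.
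\end{thm}

For a single pole with $\deg(q-q')\le2$ these are the supernova graphs, and Theorem \ref{thm:graph} is the criterion conjectured by Boalch in \cite{Bo15}.

The tame criterion was conjectured by Crawley-Boevey \cite{CB04}. Its sufficiency is due to Crawley-Boevey and Shaw \cite{CBS}. Its necessity was proved recently by Crawley-Boevey and Hubery \cite{CBH}, and also by Shu \cite{Shu}. We use these results. The sufficiency in Theorem \ref{thm:main} needs only \cite{CBS}.

For irregular poles the \emph{additive} problem, in which the underlying bundle on $\IP^1$ must be trivial, was solved in increasing generality in \cite{Bo08,HY14,Hi17}. Lattices like $\cL$ and their relation to unfolding come from the work of Hiroe and Oshima \cite{HO,Hi17}. Without the triviality condition, Arinkin's algorithm treats rigid connections \cite{Ar}, and Hausel, Mereb and Wong counted points of generic wild character varieties \cite{HMW}. Certain ramified cases, which we do not cover, are solved in \cite{KLMNS,JY}.

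The closest earlier work is that of Hiroe and Yamakawa \cite{HY25}, who construct birational Poisson maps from wild to tame character varieties. The regrouping in Lemma \ref{lem:regroup} and the map \eqref{eq:unfold} are versions of their construction. We give proofs because we need to know its image and its effect on subconnections. The main new step is Section \ref{sn:nonempty}.

Sections \ref{sn:roots} and \ref{sn:monod} collect background on the tame problem and on Stokes data. Section \ref{sn:cell} describes the big cell, and Section \ref{sn:nonempty} shows that it is not empty. Theorems \ref{thm:main} and \ref{thm:unfold} are deduced in Section \ref{sn:irred}, and Theorem \ref{thm:graph} in Section \ref{sn:graph}.

\section{Star-Shaped Root Systems}\label{sn:roots}

A graph without loops has a root lattice with basis $e_v$ indexed by the nodes. It carries the symmetric form with $(e_v,e_v)=2$ and $-(e_v,e_{v'})$ equal to the number of edges joining $v$ and $v'$. We use the usual Kac--Moody roots \cite{Kac} and write $p(\gamma)=1-(\gamma,\gamma)/2$.

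Let $\Gamma$ be a star with centre $0$ and $N$ legs, the $s$th leg having nodes $[s,1],\dots,[s,w_s-1]$. For $\gamma\in\IZ^\Gamma$ put $\gamma_{s,0}=\gamma_0$ and $\gamma_{s,w_s}=0$. We call $\gamma_0$ the \emph{rank} of $\gamma$, and the numbers $\mu_{s,l}=\gamma_{s,l-1}-\gamma_{s,l}$, for $1\le l\le w_s$, its \emph{multiplicities}. On each leg they sum to $\gamma_0$, and
\begin{equation}\label{eq:form}
(\gamma,\gamma)=2\gamma_0^2+\sum_s\Bigl(\sum_l\mu_{s,l}^2-\gamma_0^2\Bigr).
\end{equation}
Reflections at the nodes of a leg permute its multiplicities. Hence a root of positive rank has non-negative multiplicities: otherwise we could move a negative one to the end of its leg and obtain a root with coordinates of both signs. A positive root of rank zero lives on one leg, where it has one multiplicity $-1$ and a later one $+1$.

{\bf The tame problem.}\ \ Take conjugacy classes $\cC_1,\dots,\cC_N\subset GL_n(\IC)$ and list the roots $\lambda_{s,1},\dots,\lambda_{s,w_s}$ of their minimal polynomials. Let $\alpha\in\IZ^\Gamma$ have rank $n$, with $\alpha_{s,l}$ the rank of $(M-\lambda_{s,1})\cdots(M-\lambda_{s,l})$ for $M\in\cC_s$. For $\gamma$ with multiplicities $\mu$ put $\lambda^\gamma=\prod\lambda_{s,l}^{\mu_{s,l}}$.

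Write $\alpha\in\Sigma_\lambda$ if $\alpha$ is a positive root, $\lambda^\alpha=1$, and $p(\alpha)>\sum p(\gamma^j)$ for each decomposition of $\alpha$ into two or more positive roots with $\lambda^{\gamma^j}=1$.

\begin{defn}
An automorphism $M$ of $V$ has \emph{type} $(\lambda_l;\mu_l)_{l=1}^w$ if there is a flag $V=F_0\supset\dots\supset F_w=0$ with $\dim F_{l-1}/F_l=\mu_l$ and $(M-\lambda_l)F_{l-1}\subset F_l$.
\end{defn}

\begin{thm}[\cite{CBS,CBH,Shu}]\label{thm:tame}
1) There is an irreducible tuple $M_s\in\cC_s$ with $M_1\cdots M_N=1$ if and only if $\alpha\in\Sigma_\lambda$.

2) Suppose $\alpha\in\Sigma_\lambda$. Let $M_1\cdots M_N=1$, where each $M_s$ has the type given by the $\lambda_{s,l}$ and the multiplicities of $\alpha$. Then $(M_s)$ is a limit of irreducible tuples as in 1).
\end{thm}

Part 2) is \cite[Theorem 1.11]{CBS}, which says that for $\alpha\in\Sigma_\lambda$ the simple representations are dense among the representations of dimension $\alpha$ of the multiplicative preprojective algebra. The translation is in \cite[\S8]{CBS}: the flags make $(M_s)$ into such a representation, and the simple ones give irreducible tuples in the classes $\cC_s$.

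{\bf The unfolded problem.}\ \ Fix a pole and drop its index. Let $k$ be the maximum of $\deg(q-q')$ for $q,q'\in I$. For $j\ge1$ say that $q$ and $q'$ are in the same \emph{$j$-block} if $\deg(q-q')<j$. Thus $1$-blocks are single elements and $I$ is a single $(k+1)$-block. Order $I$ so that all blocks are intervals. A particular such order is chosen in Section \ref{sn:monod}; changing it only permutes multiplicities below.

At every pole choose constants $t_{j,b}\in\IC^*$, for $1\le j\le k$ and $b$ a $j$-block. We call them \emph{generic} if no non-trivial monomial in them, taken over all the poles, lies in the group generated by the $\xi_{q,l}$. Let $\tau_q$ be the product of the $t_{j,b}$ with $q\in b$. The \emph{unfolded problem} is the tame problem in which each pole is replaced by the following $k+1$ classes:

$\bullet$ the class $\cC_0$ of $\bigoplus_q\tau_q^{-1}h_q$, where $h_q\in C_q$, with its roots $\tau_q^{-1}\xi_{q,l}$ listed in the order of $q$ and then of $l$;

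$\bullet$ for $1\le j\le k$, the semisimple class $\cC_j$ in which $t_{j,b}$ is an eigenvalue of multiplicity $\sum_{q\in b}n_q$.

From now on $\Gamma$, $\alpha$ and $\lambda$ refer to this problem, with generic constants. Define an injection $\iota:\cL\to\IZ^\Gamma$ by giving $\iota(\beta)$ the multiplicities $\beta_{q,l}$ on the leg of $\cC_0$ and $\sum_{q\in b}\beta_q$ on the leg of $\cC_j$. Then $\alpha=\iota(d)$. Two elements $q,q'$ lie in different $j$-blocks for exactly $\deg(q-q')$ values of $j$, so \eqref{eq:form} shows that $p(\iota(\beta))$ is given by \eqref{eq:p}. Comparing the exponents of the $t_{j,b}$ gives
\begin{equation}\label{eq:rel}
\lambda^\gamma=1\quad\Longleftrightarrow\quad\gamma=\iota(\beta)\ \text{ with }\ \beta\in\cL\ \text{ and }\ \xi^\beta=1.
\end{equation}
Therefore the two conditions in Theorem \ref{thm:main} say precisely that $\alpha\in\Sigma_\lambda$.

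\section{The Monodromy Map}\label{sn:monod}

Fix a pole, and let $V=\bigoplus_{q\in I}V_q$ be a graded space with $\dim V_q=n_q$. For $J\subset I$ write $V_J=\bigoplus_{q\in J}V_q$. Let $L_j\subset GL(V)$ be the subgroup preserving $V_b$ for every $j$-block $b$, so that
$$L_1\subset L_2\subset\dots\subset L_{k+1}=GL(V).$$
Let $N_j^+$ and $N_j^-$ be the groups of block upper and block lower unitriangular matrices for the $j$-blocks, and put $U_j^\pm=N_j^\pm\cap L_{j+1}$. Each element of $N_j^\pm$ factors uniquely in $U_j^\pm U_{j+1}^\pm\cdots U_k^\pm$.

We need the irregular Riemann--Hilbert correspondence, with the Stokes matrices sorted by level and grouped into half-periods. See \cite{Mal,MR} and \cite[\S\S7--9 and Appendix A]{Bo14}.

\begin{thm}\label{thm:RH}
Each $I_i$ has an order, in which blocks are intervals, such that connections with the given $I_i$ and $n_q$ are classified by the following data, up to isomorphism. There is an $n$-dimensional space $V$, and for each pole there are

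$\bullet$ a grading $V=\bigoplus V_q$ and an element $h=\bigoplus h_q\in L_1$,

$\bullet$ for $1\le j\le k$, elements $u_{j,1},\dots,u_{j,2j}$ lying alternately in $U_j^+$ and $U_j^-$.

\noindent These satisfy $\rho_1\cdots\rho_m=1$, where the monodromy around a pole is
$$\rho=h\,(u_{1,1}u_{1,2})\cdots(u_{k,1}\cdots u_{k,2k}).$$
The monodromy of $R_q$ is $h_q$. Subconnections correspond to the subspaces of $V$ that are graded for each of the $m$ gradings and preserved by all the $h$ and $u$.
\end{thm}

\begin{lem}\label{lem:regroup}
In Theorem \ref{thm:RH} the elements $u$ at a pole may be replaced by elements $n_j^\pm\in N_j^\pm$, for $1\le j\le k$, with
$$\rho=h\,n_1^+n_1^-\,n_2^+n_2^-\cdots n_k^+n_k^-.$$
\end{lem}

\begin{proof}
If $j<j'$ then $U_j^\pm\subset L_{j'}$ normalises both $U_{j'}^+$ and $U_{j'}^-$. So factors of different levels can be moved past each other, reversibly, by conjugating the one of higher level. Factor each $n_l^\pm$ in $U_l^\pm\cdots U_k^\pm$. The resulting word has $2j$ letters of level $j$, with alternating signs, and is thus a shuffle of the word in Theorem \ref{thm:RH}.

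An operator preserving a graded subspace has block diagonal parts that preserve it too. Hence a graded subspace preserved by $n_l^\pm$ is preserved by each of its factors, and the description of subconnections is unchanged.
\end{proof}

We call the gradings together with the elements $h$ and $n_j^\pm$ \emph{Stokes data}. When $k=1$ and all $n_q=1$, the triples $(h,n_1^+,n_1^-)$ form the group $G^*$ of \cite{Bo01}, up to a covering.

The monodromy map will have to be evaluated at resonant exponents. Given complex numbers $\theta=(\theta_{q,l})$, let $Q$ act on $V_q$ by $q$, and let $\Lambda_\theta$ be diagonal, with the entry $\theta_{q,l}$ repeated $d_{q,l}$ times on $V_q$.

\begin{lem}\label{lem:formal}
Suppose that in some holomorphic frame near a pole a connection has matrix
\begin{equation}\label{eq:polar}
dQ+\Lambda_\theta\,\frac{dz}{z}+\text{holomorphic terms}.
\end{equation}
Then it is formally $\bigoplus e^q\otimes R_q$, and the monodromy of $R_q$ has type $(e^{2\pi i\theta_{q,l}};d_{q,l})_l$.
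\end{lem}

\begin{proof}
Apply the formal splitting lemma \cite{Was} to the $k$-blocks, then to the $(k-1)$-blocks within them, and so on. This removes the terms off the block diagonal without changing the polar part. So $R_q$ has a simple pole whose residue is the restriction of $\Lambda_\theta$ to $V_q$. Truncating its matrix at a high order does not change its isomorphism class, so we may take the matrix to be convergent.

If the $\theta_{q,l}$ are distinct modulo $\IZ$, the monodromy is conjugate to the exponential of $2\pi i$ times the residue, and has the stated type. In general, perturb $\theta$ to this case. The monodromy varies continuously and flag varieties are compact, so the conclusion passes to the limit.
\end{proof}

\section{Stokes Data as a Big Cell}\label{sn:cell}

In this section each $h_q$ is assumed to have its eigenvalues among the $\xi_{q,l}$. Let $t_j$ act on $V_b$ by $t_{j,b}$, and put $\tau=t_1\cdots t_k$. These operators commute with $h$ and normalise all the $N_j^\pm$. After conjugating the $n_j^\pm$ by them, which changes neither the set of Stokes data nor the subconnections, we may write
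\begin{equation}\label{eq:word}
\rho=h\tau^{-1}\cdot n_1^+\,t_1n_1^-\cdot n_2^+\,t_2n_2^-\cdots n_k^+\,t_kn_k^-.
\end{equation}
Put $y_j=(n_{j+1}^+\cdots n_k^+)^{-1}$, so that $y_k=1$ and $y_j^{-1}y_{j+1}=n_{j+1}^+$. The \emph{unfolding} of the data at the pole is
\begin{equation}\label{eq:unfold}
M_0=h\tau^{-1}n_1^+y_1^{-1},\qquad M_j=y_j\,t_jn_j^-\,y_j^{-1}\quad(1\le j\le k).
\end{equation}
(If $k=0$ then $M_0=h$.) Clearly $M_0M_1\cdots M_k=\rho$. The matrices $M_0$ and $t_jn_j^-$ are block triangular, and their diagonal blocks have disjoint spectra. Hence $M_0$ is conjugate to $h\tau^{-1}$, and $M_j\in\cC_j$ for $j\ge1$.

Conversely, consider any tuple with $M_j\in\cC_j$ for $j\ge1$, and with $M_0$ having the characteristic polynomial of $\cC_0$. Let $E_q$ be the sum of the generalised eigenspaces of $M_0$ for the eigenvalues $\tau_q^{-1}\xi_{q,l}$, and let $E_{j,b}$ be the $t_{j,b}$-eigenspace of $M_j$. A \emph{$j$-cut} is a partition $I=J\sqcup J'$ in which $J$ is an initial segment and a union of $j$-blocks. It determines two subspaces of complementary dimensions,
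$$A(J)=\bigoplus_{q\in J}E_q,\qquad B_j(J')=\bigoplus_{b\subset J'}E_{j,b}.$$

\begin{defn}
The tuple $(M_0,\dots,M_k)$ is \emph{in the big cell} if $A(J)\cap B_j(J')=0$ for all $1\le j\le k$ and all $j$-cuts.
\end{defn}

Among tuples with fixed characteristic polynomials these subspaces vary continuously, so the condition is open.

\begin{prop}\label{prop:cell}
A tuple as above is an unfolding if and only if it is in the big cell. In that case $h_q$ is conjugate to the restriction of $\tau_qM_0$ to $E_q$.
\end{prop}

\begin{proof}
For an unfolding, $A(J)=V_J$ and $B_j(J')=y_jV_{J'}$. These are transverse because $y_j$ preserves $V_J$. The last statement is also clear from \eqref{eq:unfold}.

Suppose the tuple is in the big cell, with $k\ge1$. The opposite flags $A$ and $B_1$ define a grading of $V$ with $V_J=A(J)$ and $V_{J'}=B_1(J')$. The group $N_j^+$ of this grading acts transitively on the flags opposite to the flag of subspaces $A(J)$ given by the $j$-cuts. So, starting from $x_1=1$, we can choose $n_j^+\in N_j^+$ successively for $j\ge2$ such that $x_j=x_{j-1}n_j^+$ satisfies
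$$x_jV_{J'}=B_j(J')\quad\text{for all $j$-cuts}.$$
Then $x_j^{-1}M_jx_j=t_jn_j^-$ for some $n_j^-\in N_j^-$. Since $x_k^{-1}M_0$ preserves the flag $A$, it equals $h\tau^{-1}n_1^+$ with $h\in L_1$ and $n_1^+\in N_1^+$. For these data $y_j=x_k^{-1}x_j$, so their unfolding is $(x_k^{-1}M_jx_k)_j$. Conjugating the data, including the grading, by $x_k$ finishes the proof.
\end{proof}

Unfolding at every pole turns Stokes data into a tuple of matrices with product $1$.

\begin{prop}\label{prop:sub}
The subconnections correspond exactly to the subspaces of $V$ preserved by all the unfolded matrices.
\end{prop}

\begin{proof}
A graded subspace is preserved by the $t_j$, so one direction follows from \eqref{eq:unfold}.

Let $W$ be preserved by all the unfolded matrices. The product of their determinants on $W$ is $1$. As the constants are generic, the exponent of each $t_{j,b}$ in this product vanishes:
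$$\dim(W\cap E_{j,b})=\sum_{q\in b}\dim(W\cap E_q).$$
Fix a pole with $k\ge1$. For each $j$-cut, the transverse subspaces $W\cap A(J)$ and $W\cap B_j(J')$ now have complementary dimensions in $W$, so $W$ is their sum. Put $W_j=y_j^{-1}W$. It follows that
$$W_j=(W_j\cap V_J)\oplus(W_j\cap V_{J'})$$
for every $j$-cut, and hence that $W_j$ is graded by $j$-blocks.

We have $W_j=n_{j+1}^+W_{j+1}$. Both sides are graded by $(j+1)$-blocks, and $n_{j+1}^+$ acts trivially on the associated graded space of the corresponding flag. Therefore $W_j=W_{j+1}$.

Thus $W=W_k=W_1$ is graded and is preserved by $n_2^+,\dots,n_k^+$, and so by all the $y_j$ and $t_j$. By \eqref{eq:unfold} it is preserved by each $n_j^-$ and by $h\tau^{-1}n_1^+$. Taking the block diagonal part of this last operator shows that $W$ is preserved by $h$, and then by $n_1^+$.
\end{proof}

\section{The Big Cell is Not Empty}\label{sn:nonempty}

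We begin with a statement about the tame problem alone.

\begin{prop}\label{prop:trans}
Let $\cC_1,\dots,\cC_N\subset GL_n(\IC)$ be semisimple classes. Suppose that for $0<r<n$ it is impossible to choose $r$ eigenvalues from each class, counted with multiplicity, with total product $1$. Let
$$Y=\{(M_s)\in\cC_1\times\dots\times\cC_N\ :\ M_1\cdots M_N=1\}.$$
Fix $s\ne s'$. Let $A$ and $B$ be sums of eigenspaces of $M_s$ and of $M_{s'}$ respectively, for fixed sets of eigenvalues, with $\dim A+\dim B=n$. Then $A\cap B=0$ on a dense open subset of $Y$.
\end{prop}

\begin{proof}
The relation may be rotated cyclically, and $M_{s'}$ may be moved to the left past other factors by conjugating them. These moves are isomorphisms between spaces of the same kind, and they leave $M_s$ and $M_{s'}$ unchanged. So we may assume that $s=1$ and $s'=2$.

Put $P_s=M_1\cdots M_s$. If each $M_s$ is varied by $[X_s,M_s]$ then the variation of the product is
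$$D(X)=\sum_s\bigl(P_{s-1}X_sP_{s-1}^{-1}-P_sX_sP_s^{-1}\bigr).$$
For any matrix $\eta$ we have
\begin{equation}\label{eq:dual}
\tr(\eta D(X))=\sum_s\tr\bigl((\eta_{s-1}-\eta_s)X_s\bigr),\qquad\eta_s=P_s^{-1}\eta P_s.
\end{equation}
By the hypothesis on eigenvalues, every point of $Y$ is irreducible. So only scalar $\eta$ annihilate the image of $D$, and this image is $\mathfrak{sl}_n$. Hence $Y$ is smooth, and every $X\in\ker D$ is the velocity of a curve in $Y$.

Suppose the proposition is false. Then $A\cap B$ has constant positive dimension near some point of $Y$. At this point choose a non-zero vector $v\in A\cap B$ and a non-zero functional $\phi$ vanishing on $A+B$. Let $R$ be the operator $x\mapsto\phi(x)v$.

Along a curve with velocity $X\in\ker D$, the vector $v$ extends to a section of $A\cap B$. Its derivative $\dot v$ satisfies $\dot v-X_1v\in A$ and $\dot v-X_2v\in B$. Therefore $\tr(R(X_1-X_2))=0$ on $\ker D$, and this functional equals $\tr(\eta D(X))$ for some $\eta$. By \eqref{eq:dual},
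$$\eta_1=\eta-R,\qquad\eta_2=\eta_3=\dots=\eta_N=\eta.$$
Thus $\eta$ commutes with $M_3,\dots,M_N$, and $[\eta,M_2]=RM_2$.

Let $\cA$ be the unital algebra generated by $M_3,\dots,M_N$. For $a\in\cA$ and $g=M_2a$ we have $[\eta,g]=Rg$. Hence for $e\ge1$
\begin{equation}\label{eq:comm}
\phi(g^ev)=\tr(Rg^e)=\tr([\eta,g]g^{e-1})=0,
\end{equation}
and also $\phi(v)=0$. So, over the field of rational functions on the vector space $\cA$, the vector $v$ generates a proper non-zero $g$-invariant subspace. By Gauss's lemma $\det(x-M_2a)$ has a factor $f(x,a)$ that is polynomial in $(x,a)$ and monic in $x$ of some degree $0<r<n$. Being a factor of a homogeneous polynomial, it is homogeneous.

Put $\chi(a)=(-1)^rf(0,a)$. This is a polynomial of degree $r$ dividing $\det a$, and each value $\chi(a)$ is a product of $r$ eigenvalues of $M_2a$.

Now $\det a$ is the product of the determinants of $a$ on the composition factors of the $\cA$-module $\IC^n$. By Burnside's theorem $\cA$ maps onto the endomorphism algebra of each factor, so these determinants are irreducible polynomials on $\cA$. Hence $\chi=\chi(1)\chi_0$, where $\chi_0$ is the product of the determinants on some of the composition factors, of total dimension $r$. In particular $\chi_0$ is multiplicative, and $\chi_0(a)$ is a product of $r$ eigenvalues of $a$.

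Finally take $a=M_3\cdots M_N$, so that $M_2a=M_1^{-1}$. Then
$$\chi(a)^{-1}\cdot\chi(1)\cdot\chi_0(M_3)\cdots\chi_0(M_N)=1.$$
The factors are products of $r$ eigenvalues of $M_1,M_2,M_3,\dots,M_N$ respectively. This contradicts the hypothesis.
\end{proof}

\begin{rmk}
The proof was guided by Poisson geometry. A minor that vanishes identically on $Y$ has zero bracket with every function. The identities \eqref{eq:comm} are modelled on its Goldman brackets \cite{Go} with the traces $\tr(g^e)$.
\end{rmk}

The hypothesis on eigenvalues was essential to this argument. We now remove it from the existence statement by using the monodromy map. Shifting exponents by integers is familiar from the tame case \cite{CB04}.

\begin{prop}\label{prop:exist}
Suppose $d$ is a positive root and $\xi^d=1$. Then there exist Stokes data in which each $h_q$ has type $(\xi_{q,l};d_{q,l})_l$.
\end{prop}

\begin{proof}
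Let $c$ be the greatest common divisor of the $d_{q,l}$, and let $c'$ be the order of the root of unity $\xi^{d/c}$. If $c>1$ then $d$ is an imaginary root, so $(c'/c)d$ is also a root \cite[Chapter 5]{Kac}. Data for $d$ may be obtained as the direct sum of $c/c'$ copies of data for $(c'/c)d$. So we may assume that $\xi^{d/c}$ has order exactly $c$.

Choose $\theta^0$ with $\xi_{q,l}=\exp(2\pi i\theta^0_{q,l})$, and consider the affine hyperplane
$$\cH=\{\theta\ :\ \theta\cdot d=\theta^0\cdot d\}.$$
Note that $\theta^0\cdot d\in\IZ$. Call $\theta\in\cH$ \emph{very general} if the only integer vectors $\beta$ with $\theta\cdot\beta\in\IZ$ are the integer multiples of $d$. By the assumption on $\xi^{d/c}$, this excludes only a countable union of proper affine subspaces of $\cH$.

Let $\theta$ be very general. Consider the problem with the same sets $I_i$ and the semisimple formal monodromy $\exp(2\pi i\Lambda_\theta)$, and unfold it with constants that are generic for these eigenvalues. The graph $\Gamma$ and the vector $\alpha$ are as before. By \eqref{eq:rel}, the new eigenvalues $\lambda$ satisfy $\lambda^\gamma=1$ exactly when $\gamma\in\IZ\alpha$. So $\alpha\in\Sigma_\lambda$, and the tame space $Y$ is non-empty by Theorem \ref{thm:tame}.

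For the same reason the hypothesis of Proposition \ref{prop:trans} holds. Apply that proposition to the pair $(M_0,M_j)$, for every pole, every $j$ and every $j$-cut. A finite intersection of dense open sets is non-empty, so some point of $Y$ is in the big cell at every pole. Proposition \ref{prop:cell} and Theorem \ref{thm:RH} then provide a connection with formal monodromy $\exp(2\pi i\Lambda_\theta)$. Extend it across the poles using the formal bases in which its matrix is $dQ+\Lambda_\theta dz/z$. We obtain a vector bundle $E$ on $\IP^1$, with a connection of the form \eqref{eq:polar} at every pole.

For each bundle $E$ on $\IP^1$, let $\Theta_E\subset\cH$ be the set of $\theta$ for which $E$ has a connection, holomorphic away from the $a_i$, that has the form \eqref{eq:polar} in suitable frames. The connections on $E$ with poles of bounded order form a finite dimensional affine space. Condition \eqref{eq:polar} is algebraic in the connection, in $\theta$ and in a finite jet of the frames. Hence $\Theta_E$ is constructible.

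There are only countably many $E$, and we have shown that the sets $\Theta_E$ cover the very general points of $\cH$. So one of them is Zariski dense, and therefore contains a non-empty Zariski open subset of $\cH$. On the other hand the set
$$\{\theta^0+\nu\ :\ \nu\text{ is an integer vector with }\nu\cdot d=0\}$$
is Zariski dense in $\cH$. It must meet $\Theta_E$. By Lemma \ref{lem:formal}, the Stokes data of the resulting connection have the required types.
\end{proof}

\section{Irreducible Connections}\label{sn:irred}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:unfold}]
Fix any generic unfolding constants, and consider the statements:

(a) there is an irreducible solution;

(b) the unfolded problem has an irreducible solution;

(c) $\alpha\in\Sigma_\lambda$.

\noindent By \eqref{eq:rel}, statement (c) is the criterion in Theorem \ref{thm:main}. So it is enough to show that the three are equivalent.

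If (a) holds, unfold the Stokes data of an irreducible solution. The resulting matrices lie in the unfolded classes, and they are irreducible by Proposition \ref{prop:sub}. This gives (b), and (b) implies (c) by Theorem \ref{thm:tame}.

Suppose (c) holds, and unfold the Stokes data of Proposition \ref{prop:exist}. We get a tuple with product $1$ that is in the big cell at every pole. The matrices $M_j$ with $j\ge1$ lie in $\cC_j$. Each $M_0$ is conjugate to $\bigoplus\tau_q^{-1}h_q$, so concatenating the flags of the $h_q$ shows that it has the type prescribed by $\lambda$ and $\alpha$.

By part 2) of Theorem \ref{thm:tame}, this tuple is a limit of irreducible tuples in the unfolded classes. The big cell is open, so one of these is in the big cell at every pole. By Proposition \ref{prop:cell} it is the unfolding of Stokes data with $h_q\in C_q$. By Proposition \ref{prop:sub} the corresponding connection is irreducible. This gives (a).
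\end{proof}

\section{Graphs and Irregular Types}\label{sn:graph}

It remains to compare $\Gamma$ with $\Gamma'$ when only one pole is irregular. We need a simple fact about stars.

\begin{lem}\label{lem:orth}
Two orthogonal positive imaginary roots of $\Gamma$ are proportional.
\end{lem}

\begin{proof}
Call them $\gamma$ and $\gamma'$, and let $J=\supp\gamma'$. The Weyl group preserves the positive imaginary roots, so we may assume that $(\gamma,e_v)\le0$ for all $v$. Then $(\gamma,e_v)=0$ for $v\in J$.

Both supports are connected and contain the centre, because the legs have finite type. A node adjacent to $\supp\gamma$ but outside it has $(\gamma,e_v)<0$. Hence $J\subset\supp\gamma$. For $v\in J$, the number $(\gamma|_J,e_v)$ is the sum of the $\gamma_{v'}$ over the neighbours $v'\notin J$ of $v$, so it is non-negative.

By \cite[Theorem 4.3]{Kac} the graph $J$ is of finite or affine type. It supports an imaginary root, so it is affine, and then all the numbers $(\gamma|_J,e_v)$ vanish. Thus $\supp\gamma=J$, and both roots lie in the one-dimensional radical of the form on $J$.
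\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
For the form of $\Gamma'$, the chain attached to $q\in I_1$ contributes $\sum_l\beta_{q,l}^2-\beta_q^2$ to $(\beta,\beta)$. The chain of a regular singular pole contributes $\sum_l\beta_{q,l}^2-r^2$. The nodes in $I_1$ contribute
$$2\sum_q\beta_q^2-\sum_{q\ne q'}\bigl(\deg(q-q')-1\bigr)\beta_q\beta_{q'}.$$
Adding these and using $r=\sum_{q\in I_1}\beta_q$ gives $2-2p(\beta)$, with $p$ as in \eqref{eq:p}. So $\iota:\IZ^{\Gamma'}\to\IZ^\Gamma$ is an isometric embedding, and we suppress it from the notation.

Let $\epsilon_v$ be the simple roots of $\Gamma'$. Each is a positive real root of $\Gamma$. Indeed $\epsilon_{[q,l]}$ is a simple root on a leg, and $\epsilon_q$ is the indicator function of a subtree containing the centre.

First we show that roots of $\Gamma'$ are roots of $\Gamma$, by a standard argument (compare \cite{FN}). For $v\ne v'$ the vector $\epsilon_v-\epsilon_{v'}$ has square at least $4$, so it is not a root. Root vectors for the $\pm\epsilon_v$ in the Kac--Moody algebra of $\Gamma$ therefore satisfy the Chevalley relations of $\Gamma'$. The subalgebra they generate is graded by $\IZ^{\Gamma'}$, and their coroots are linearly independent. By the definition of a Kac--Moody algebra \cite[Chapter 1]{Kac}, this subalgebra maps onto the derived algebra attached to $\Gamma'$, preserving the grading. So every positive root of $\Gamma'$ is a positive root of $\Gamma$.

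Conversely, let $\beta\in\cL$ be a positive root of $\Gamma$. We claim that its $\Gamma'$-coordinates are non-negative. If it has positive rank, they are sums of multiplicities, which are non-negative. If it has rank zero then it lives on one leg, so all the $\beta_q$ vanish. Its multiplicities $-1$ and $+1$ then belong to the same $q$, and $\beta$ is a sum of roots $\epsilon_{[q,l]}$. This proves the claim.

Now use induction on the $\Gamma'$-height of $\beta$. We may assume that $\beta$ is not one of the $\epsilon_v$, and hence not a multiple of one.

If $(\beta,\epsilon_v)>0$ for some $v$, the reflection of $\beta$ in $\epsilon_v$ is a root of $\Gamma$ lying in $\cL$. It still has a positive $\Gamma'$-coordinate, so by the claim it is a positive root. It has smaller height, so it is a root of $\Gamma'$, and hence so is $\beta$.

Otherwise $(\beta,\epsilon_v)\le0$ for all $v$. The restriction of $\beta$ to each connected component of its support in $\Gamma'$ is then a positive imaginary root of $\Gamma'$ \cite[Theorem 5.4]{Kac}, and so also of $\Gamma$. Two such restrictions would be orthogonal and not proportional, which Lemma \ref{lem:orth} forbids. So the support is connected, and $\beta$ is a root of $\Gamma'$.
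\end{proof}

\end{document}
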